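\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,booktabs,array,enumitem,microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\E}[1]{\mathbb E\!\left[#1\right]}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf 1}
\newcommand{\lgn}{\lfloor\log_2 n\rfloor}

\title{The Round Complexity of Envy-Free Division: Cake and Chores}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how many rounds of parallel cutting are needed to divide a cake
or a chore among $n$ agents without envy. In one round the agents make a batch
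of cuts simultaneously and then evaluate the pieces. For arbitrary nonatomic
valuations, we give a randomized protocol that uses $\lgn+1$ rounds and
$O(n^9/\delta)$ Robertson--Webb queries. It reports failure with probability
at most $\delta$ and otherwise returns a complete, exactly envy-free
allocation. The number of rounds is optimal for every $n\ge4$. With one round
fewer, no protocol whose query count is bounded by a function of $n$ succeeds
with any fixed positive probability. To our knowledge, neither a sublinear
upper bound nor a lower bound growing with $n$ was known. If a part worth at
most $\eps$ may stay unallocated, two rounds give exact envy-freeness for
every $n$.
\end{abstract}

\section{Introduction}\label{sec:intro}

A division of a heterogeneous resource is envy-free when every agent finds her
own share at least as good as each other share. The resource may be a cake,
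which the agents want, or a chore, which they would rather avoid. A protocol
finds such a division by asking the agents to cut and to evaluate. Many
questions can be put at once, but a question that depends on an earlier answer
has to wait for it. We ask how many rounds of such waiting are unavoidable.

For proportional division this is well understood. Balkanski, Br\^anzei,
Kurokawa, and Procaccia~\cite{BBKP14} showed that one simultaneous message
from each agent suffices, and Br\^anzei, Paparas, and Recker~\cite{BPR20}
studied the tradeoff between rounds and queries. For envy-freeness, one
simultaneous message does not suffice~\cite{BBKP14}. Envy-free protocols with
polynomially many queries have appeared in the last few months, first
randomized~\cite{MS26,FH26} and then deterministic~\cite{Aziz26}, but their
analyses allow polynomially many dependent steps. These results leave the
number of rounds anywhere between a constant and a polynomial in $n$.

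We show that for randomized protocols the answer is exactly $\lgn+1$, for every
$n\ge4$ and for both cake and chores. Our protocol makes polynomially many
queries and works for all nonatomic measures. Stopped after its second round,
it gives an exactly envy-free allocation of all but an $\eps$ fraction of the
resource. The logarithm is therefore the cost of allocating everything.

The matching lower bound allows any number of queries that is bounded
independently of the input, and any fixed positive success probability. It
holds for piecewise-constant densities between $1/2$ and $3/2$. Thus even a
tower of exponentials in $n$ queries cannot save a round.

The protocol is built on the stable witnesses that Farhadi and
Hajiaghayi~\cite{FH26} introduced to reduce the number of queries. After a few
suitably chosen cells are removed from a random grid, a fresh cut is unlikely
to reveal much more disagreement than the grid already shows. We use this to
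let all agents cut their shares at the same moment. Reordering the remaining
cells by the Steinitz lemma makes those shares fit together almost perfectly.
The gaps between them are so small that at most half of the agents can divide
them without causing envy. For the lower bound, we arrange the agents in a
binary tree of increasingly similar groups. Each level of the tree forces the
boundaries between its groups to be fixed one round earlier.

\begin{table}[t]
\centering\small
\renewcommand{\arraystretch}{1.15}
\begin{tabular}{@{}>{\raggedright\arraybackslash}p{.21\linewidth}>{\raggedright\arraybackslash}p{.36\linewidth}>{\raggedright\arraybackslash}p{.36\linewidth}@{}}
\toprule
Setting & Earlier work & This paper\\
\midrule
Complete division, upper bound & Up to $n(n-1)$ successive iterations~\cite{FH26}; $O(n)$ successive adaptive trimming calls for cake~\cite{Aziz26} & $\lgn+1$ rounds and $O(n^9/\delta)$ queries; Theorem~\ref{thm:upper}.\\
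\midrule[.25pt]
Leftover at most $\eps$ & The shrinking step of~\cite{FH26} corrects the $n$ shares one after another & Two rounds; Theorem~\ref{thm:partial}.\\
\midrule[.25pt]
Complete division, lower bound & No simultaneous protocol for cake~\cite{BBKP14} & $\lgn+1$ rounds for $n\ge4$, under any query bound; Theorem~\ref{thm:lower}.\\
\bottomrule
\end{tabular}
\caption{Adaptivity in exact envy-free division. Our results cover both cake
and chores. The upper bounds are randomized and report failure with
probability at most $\delta$.}
\end{table}

\section{Model and main results}\label{sec:model}

Agent $i\in[n]$ has a nonatomic Borel probability measure $\mu_i$ on $[0,1]$,
with $F_i(x)=\mu_i([0,x])$. An allocation $A=(A_1,\ldots,A_n)$ consists of
disjoint finite unions of intervals. It is \emph{complete} if it covers
$[0,1]$. We ignore the ownership of endpoints. Put $\sigma=1$ for cake and
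$\sigma=-1$ for chores, and define the \emph{margins}
\[
 g_{ij}(A)=\sigma\bigl(\mu_i(A_i)-\mu_i(A_j)\bigr).
\]
The allocation is \emph{envy-free} if all margins are nonnegative.

We use the queries of Robertson and Webb~\cite{RW98}. An \emph{Eval} returns
$\mu_i([a,b])$. A \emph{Cut} is given $i$, $a$, and a feasible value $t$, and
returns the leftmost $x\ge a$ with $\mu_i([a,x])=t$.

A protocol maintains a list of \emph{marks}, initially $0$ and $1$. In a
\emph{round} it submits a finite batch of requests, which depends only on its
random tape and on earlier rounds. A request is either a Cut starting at an
earlier mark or a point named by the protocol, and each request creates a
mark. The round closes with Evals that reveal $F_i(x)$ for every agent $i$ and
every new mark $x$. The endpoints of the output must be marks. For example,
cut-and-choose takes one round and the Selfridge--Conway protocol takes three.
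All Cuts and Evals count as queries. Protocols are measurable, compute exactly
with real numbers, and may draw uniform reals.

\subsection{A protocol with logarithmically many rounds}

\begin{theorem}\label{thm:upper}
Let $n\ge2$ and $\delta\in(0,1)$. For cake and for chores, there is a
randomized protocol with at most $\lgn+1$ rounds and $O(n^9/\delta)$ queries
that, on every profile, reports failure with probability at most $\delta$ and
otherwise returns a complete envy-free allocation.
\end{theorem}

\begin{theorem}\label{thm:partial}
Let $n\ge2$ and $\delta,\eps\in(0,1)$. For cake and for chores, there is a
randomized protocol with two rounds and $O(n^9/\delta+n^4/\eps)$ queries that,
on every profile, reports failure with probability at most $\delta$ and
otherwise returns an envy-free allocation whose unallocated part $T$ has
$\mu_i(T)\le\eps$ for all $i$.
\end{theorem}

Both theorems are proved in Appendix~\ref{app:upper}. We have not optimized
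the query exponent, which is larger than that of the sequential protocol
in~\cite{Aziz26}.

\subsection{A matching lower bound}

\begin{theorem}\label{thm:lower}
Let $n\ge4$, $N\ge2$, and $p>0$. For cake and for chores, consider any
randomized protocol with at most $\lgn$ rounds and at most $N$ marks. There is
a profile with piecewise-constant densities in $[1/2,3/2]$ on which it returns
a complete envy-free allocation with probability at most $p$.
\end{theorem}

\begin{corollary}\label{cor:exact}
Let $n\ge4$. Among protocols that almost surely return a complete envy-free
allocation and whose expected query count is bounded over all profiles, the
infimum of the worst-case expected number of rounds is $\lgn+1$.
\end{corollary}

The proofs are in Appendix~\ref{app:lower}. Other conventions for a round
change only the constant factor. If the closing Evals are charged as a
separate batch, our protocol takes $2\lgn+2$ batches. If Cuts may start
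anywhere and the output may have boundedly many unqueried endpoints, then $r$
batches can be simulated by $2r+1$ of our rounds, so $r\ge\lgn/2$. In each
case the answer is $\Theta(\log n)$.

The lower bound applies in particular to deterministic protocols. We do not
know whether a deterministic protocol can attain $O(\log n)$ rounds.

\section{Proof overview}\label{sec:overview}

\subsection{Upper bound: halving the population}

The first round draws a fine random grid. As in~\cite{FH26}, we remove
polynomially many cells by a maximum-determinant rule and normalize each
valuation on the retained part $R$. Let $D_{ij}$ be the largest disagreement
of agents $i$ and $j$ on a retained cell. Many removed cells, called
\emph{witnesses}, show disagreement at least $D_{ij}/2$. Cutting a retained
cell at a fresh random point is unlikely to show more than $2D_{ij}$.

We sell the witnesses and use $R$ as money. For each pair of agents, lots made
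of their witnesses are offered at reserve prices halfway between their two
values. In equilibrium nobody is envious, one of the two agents buys, and the
other does not. Each of the two then strictly prefers her own package to the
other's. Summing over pairs gives margins that are large multiples of
$D_{ij}$.

Next we arrange the retained cells on a circle, in an order for which agents
$i$ and $j$ agree on every prefix to within $O(nD_{ij})$. Each agent cuts her
own payment as an arc of this circle, with a common random rotation. The
agents can do this simultaneously, because gaps of size $O(nD)$, where
$D=\max_{i,j}D_{ij}$, keep the arcs apart. The margins absorb the errors, and
only the gaps remain unallocated.

Since $D_{ij}$ is a pseudometric, the agents split into two groups at distance
at least $D/n$. Across this split every margin is at least the value of all
the gaps. We give the gaps to the smaller group and recurse. The location of
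the gaps is known approximately before they are cut, so the next grid can be
drawn in the same round. Each halving thus costs one round.

\subsection{Lower bound: one round for each level}

Consider a group of nearly identical agents. Envy-freeness forces their shares
to be nearly equal in their common valuation. Suppose that an outer boundary
of their joint share was cut by an outsider in the last round. Its value to
the group then contains noise that none of their own cuts could anticipate, so
the shares are unlikely to be equal enough. In a complete allocation a
boundary between groups has two sides, and its cutter is an outsider on at
least one. Hence, up to a small error, all boundaries between groups predate
the last round.

We apply this at each level of a binary tree, with much larger noise at higher
levels. If there are only $\lgn$ rounds, the division between the two top
groups must use first-round marks. A staircase perturbation rules this out.
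Its steps have hidden locations and very different heights. Envy-freeness
requires the length of one group's share to be adjusted by a noninteger
multiple of one height, whereas first-round marks produce only integer
multiples.

\section{Related work}\label{sec:related}

\paragraph{Bounded protocols.}
Brams and Taylor~\cite{BT95} gave a finite envy-free protocol. Bounded ones
are due to Aziz and Mackenzie~\cite{AM16} for cake and to Dehghani, Farhadi,
Hajiaghayi, and Yami~\cite{DFHY18} for chores. Ye and Bai~\cite{YB26} reduced
the cake bound to $n^{O(1)}2^n$. Aziz~\cite{Aziz26} obtains $O(n^6\log n)$
deterministic queries for cake and $O(n^7\log n)$ for chores. Handing a
residue to a group over which the other agents hold an irrevocable advantage
is a standard step in this literature. Splitting the agents at a gap in their
valuations goes back to Robertson and Webb~\cite{RW97}, whose protocol is
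finite but unbounded.

\paragraph{Randomized protocols.}
Mackenzie and Suzuki~\cite{MS26} gave the first polynomial expected bound.
They introduced the plan of computing numerical compensation on a sampled
table and then paying it in cake. The closest work to ours is~\cite{FH26},
which uses $O(n^{12}\log n)$ expected queries. Our Lemmas~\ref{lem:det}
and~\ref{lem:stable} are taken from its Appendix~F with minor changes. The
determinant rule is a two-dimensional barycentric spanner~\cite{AK08}. We
replace the random perturbation, rounding, sequential corrections, and
completion stage of~\cite{FH26} by reserve prices, a Steinitz ordering, and
halving. Aziz~\cite{Aziz26} also reports a note of Mackenzie and Suzuki with
$\widetilde O(n^5)$ expected queries. We know that note only through his
report, which mentions no bound on rounds.

\paragraph{Rounds and lower bounds.}
Besides~\cite{BBKP14,BPR20}, Br\^anzei and Nisan~\cite{BN19} study rounds of
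communication for approximately fair division. The $\Omega(n^2)$ query lower
bounds for envy-freeness~\cite{Pro09,FH26} do not limit parallelism.
Stromquist's impossibility theorem~\cite{Str08} concerns connected shares,
which we do not require. Our proof is a round elimination argument in the
spirit of~\cite{MNSW98}. Procaccia and Wang~\cite{PW17} used a related idea
for equitable division, keeping all combinations of marked values away from
balance.

\appendix

\section{Halving the population in every round}\label{app:upper}

Fix a profile and integers
\[
 q\ge1500n^7,\qquad m=\lceil1200n^7/\delta\rceil .
\]
The protocol has one preparatory round, followed by phases of one round each.

\subsection{Prepared domains}

A phase receives a set $P$ of $k\ge2$ active agents and a finite union of
intervals $U$, with $\mu_i(U)>0$ for all $i\in P$. Within a phase, agent
indices range over $P$. Write $\nu_i=\mu_i(\,\cdot\cap U)/\mu_i(U)$. We call
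$(P,U)$ \emph{prepared} if the existing marks consist of \emph{fixed marks}
and $m$ \emph{samples} with the following properties.
\begin{enumerate}[label=(P\arabic*),leftmargin=*]
\item The endpoints of $U$ are fixed marks. Every interval of $U$ between
consecutive fixed marks has $\nu_i$-value at most $3/q$ for each $i$.
\item The random choices made so far, other than the samples, determine $P$,
$U$, and the fixed marks. Given those choices, the samples are independent
draws from a nonatomic law $\rho$ on $[0,1]$ with
$\sum_{i\in P}\nu_i\le3k\rho$.
\end{enumerate}
Samples may fall outside $U$. The \emph{cells} are the intervals of $U$
between consecutive marks of either kind. All their values are known.

The first round prepares $([n],[0,1])$. Every agent cuts at each multiple of
$1/q$ of her value, which gives the fixed marks. For each sample, a uniformly
random agent cuts at a uniformly random value, so $\rho=\frac1n\sum_i\mu_i$.

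\subsection{Stable witnesses}

The two lemmas of this subsection follow~\cite[Appendix F]{FH26}. Fix a pair
$\{i,j\}$ and put $z_E=(\nu_i(E),\nu_j(E))$. The \emph{leading pair} of a
finite nonempty family of intervals is the pair $(E_1,E_2)$ of its members,
possibly equal, that maximizes $|\det(z_{E_1},z_{E_2})|$. Ties go first to the
larger $\|z_{E_1}\|_1+\|z_{E_2}\|_1$, and then to the lexicographically
smaller list of endpoints. This ranking of pairs does not depend on the
family.

\begin{lemma}[Leading pairs]\label{lem:det}
Every member $E$ of the family and every linear $f:\R^2\to\R$ satisfy
$|f(z_E)|\le|f(z_{E_1})|+|f(z_{E_2})|$.
\end{lemma}
\begin{proof}
It suffices to write $z_E=az_{E_1}+bz_{E_2}$ with $|a|,|b|\le1$. When the
largest determinant is nonzero, this follows from Cramer's rule. Otherwise
all the vectors are parallel, and the first tie rule makes $z_{E_1}$ a longest
one.
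\end{proof}

Put $\lambda=6k^3$. For each pair $\{i,j\}$ in a fixed order, repeat the
following $8k\lambda$ times: select the leading pair of the cells not yet
removed, and remove its cells. After all removals, make one \emph{final
selection} for each $\{i,j\}$. It takes the leading pair of the remaining
cells and removes nothing.

There are $\binom k2(48k^4+1)\le24k^6$ selections. By (P1), the removed cells
have total $\nu_i$-value at most $144k^6/q<1/(10k)$, so cells always remain.
Let $R$ be the union of the retained cells, and define
\[
 w_i=\frac{\mu_i}{\mu_i(R)},\qquad
 D_{ij}=\max_{E\text{ retained}}|w_i(E)-w_j(E)|,\qquad
 D=\max_{i,j}D_{ij},\qquad \Delta=(k+1)D .
\]
Since $\nu_i(R)\ge19/20$, we have $w_i\le2\nu_i$ on $U$ and
\begin{equation}\label{eq:sizes}
 w_i(U\setminus R)\le\frac1{9k},\qquad D\le\frac4q,\qquad
 \Delta\le\frac1{100k}.
\end{equation}
Every retained cell was available at every removal. By Lemma~\ref{lem:det},
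each removal for $\{i,j\}$ therefore includes a cell $E$ with
$|w_i(E)-w_j(E)|\ge D_{ij}/2$. Choosing one such cell from each removal gives
$8k\lambda$ \emph{witnesses} for $\{i,j\}$. No cell is a witness twice.

\begin{lemma}[Stability]\label{lem:stable}
There is a set $\mathcal B\subseteq U$, depending measurably on the samples,
with $\E{\rho(\mathcal B)}\le96k^6/m$ and the following property. If $[a,b]$
is a retained cell and $x\in[a,b]\setminus\mathcal B$, then
$|w_i([a,x])-w_j([a,x])|\le2D_{ij}$ for all $i,j$.
\end{lemma}
\begin{proof}
For $x$ interior to a cell, consider the \emph{augmented run} of the selection
procedure, in which $x$ is an extra mark. Put $x$ in $\mathcal B$ if it is an
endpoint of a cell selected in that run, including the final selections.

Then $\E{\rho(\mathcal B)}$ is the probability that an independent
$(m+1)$st sample is such an endpoint in the run with all $m+1$ samples. These
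samples are exchangeable, and almost surely they differ from one another and
from the fixed marks. A run selects at most $96k^6$ endpoints. The probability
is therefore at most $96k^6/(m+1)$.

The claimed property is immediate for $x\in\{a,b\}$, so let $x\notin\mathcal B$
be interior to the retained cell $E=[a,b]$. We show by induction that the
original and augmented runs make the same removals. Before a removal, their
available families are $\mathcal C\cup\{E\}$ and
$\mathcal C\cup\{[a,x],[x,b]\}$ for a common family $\mathcal C$. The original
run does not choose $E$, because $E$ is retained. The augmented run chooses
neither part, because $x\notin\mathcal B$. Both therefore choose the leading
pair of $\mathcal C$.

The augmented run's final selection for $\{i,j\}$ also avoids both parts, so
it consists of cells retained in the original run. Apply Lemma~\ref{lem:det}
to that selection, the interval $[a,x]$, and the linear function that maps
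$z_{E'}$ to $w_i(E')-w_j(E')$.
\end{proof}

\subsection{Ordering the retained cells}

We use the following form of the Steinitz lemma, due to Grinberg and
Sevast'yanov~\cite{GS80}. In any normed space of dimension $d$, a finite
family of vectors of norm at most one and sum zero can be ordered so that
every partial sum has norm at most $d$.

\begin{lemma}[Balanced order]\label{lem:order}
The retained cells can be ordered so that the union $Y$ of any initial segment
satisfies $|w_i(Y)-w_j(Y)|\le(k-1)D_{ij}$ for all $i,j$.
\end{lemma}
\begin{proof}
Pairs with $D_{ij}=0$ agree on every retained cell, so assume $D>0$. Give
$\R^P$ the seminorm $\max\{|z_i-z_j|/D_{ij}:D_{ij}>0\}$ and pass to the
quotient by its kernel. The kernel contains the all-ones vector, so the
quotient has dimension at most $k-1$. The vectors $(w_i(E))_{i\in P}$ have norm
at most one, and their sum is the all-ones vector. Apply the Steinitz lemma.
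\end{proof}

Concatenate the retained cells in this order. For a position $x$ in the
concatenation, let $H_i(x)$ be the $w_i$-value of everything before $x$.
Lemmas~\ref{lem:stable} and~\ref{lem:order} show that every position
$x\notin\mathcal B$ satisfies
\begin{equation}\label{eq:test}
 |H_i(x)-H_j(x)|\le(k+1)D_{ij}\qquad\text{for all }i,j.
\end{equation}
Repeat the concatenation periodically, so that each $H_i$ grows by one per
period.

An agent $i$ \emph{marks the level $\ell$} by producing a position $x$ with
$H_i(x)=\ell$. The known values locate a cell containing this level, so one
Cut from the left endpoint of that cell suffices. If $\ell$ is uniform modulo
one, the resulting mark has law $w_i|_R$.

\subsection{Margins from reserve prices}

\begin{lemma}[Payments]\label{lem:prices}
Without further queries, one can distribute the removed cells into bundles
$(W_i)_{i\in P}$ and find numbers $t_i\ge1/(2k)$ with
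$\sum_it_i=1-4k\Delta$ such that
\begin{equation}\label{eq:ideal}
 \sigma\bigl(w_i(W_i)+t_i-w_i(W_j)-t_j\bigr)\ge\lambda D_{ij}
 \qquad\text{for all }i,j.
\end{equation}
\end{lemma}
\begin{proof}
A \emph{package} is a set $Z$ together with a real price $\pi$. Its utility to
agent $l$ is $\sigma w_l(Z)-\pi$. We hold several sales, each of which gives
one package to every agent, and add up the results.

Fix a pair with $D_{ij}>0$. At least half of its witnesses have the same sign
of $w_i-w_j$. After exchanging $i$ and $j$ if necessary, we can form $k$
disjoint lots $Z_1,\ldots,Z_k$, each of $4\lambda$ witnesses, such that
$\sigma(w_i(Z_c)-w_j(Z_c))\ge2\lambda D_{ij}$. Set
\[
 r_c=\frac\sigma2\bigl(w_i(Z_c)+w_j(Z_c)\bigr),\qquad
 a_{lc}=\sigma w_l(Z_c)-r_c .
\]
Then $a_{ic}\ge\lambda D_{ij}$ and $a_{jc}\le-\lambda D_{ij}$ for every $c$.

Take a maximum-weight matching, not necessarily perfect, between all $k$
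agents and the lots, with weights $a_{lc}$. Linear programming duality for the
assignment problem~\cite{SS71} gives numbers $u_l,p_c\ge0$ with
$u_l+p_c\ge a_{lc}$. Equality holds on matched pairs, and the numbers of
unmatched agents and lots are zero. An agent matched to $c$ receives $Z_c$ at
price $r_c+p_c$. An unmatched agent receives nothing at price zero. Agent $l$
then has utility $u_l$ for her own package and at most $u_l$ for every other
package.

Agent $j$ is unmatched, since her weights are negative. Some lot is therefore
unmatched, which forces $u_i\ge\lambda D_{ij}>0$. Hence $i$ is matched, and
she prefers her package to the empty package of $j$ by at least
$\lambda D_{ij}$. Agent $j$ has utility at most $-\lambda D_{ij}$ for the
package of $i$, so she has the same advantage in the other direction.

After these sales, combine all unsold removed cells into one lot $Z$. Give it
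to an agent maximizing $\sigma w_l(Z)$, at a price equal to that maximum. This
sale creates no envy either.

Let $W_i$ be the union of the lots of agent $i$, and let $\pi_i$ be her total
price. Put $t_i=t-\sigma\pi_i$, where the constant $t$ is chosen to give the
required sum. Adding the comparisons from all sales
proves~\eqref{eq:ideal}. Its instances $(i,j)$ and $(j,i)$, together
with~\eqref{eq:sizes}, give $|t_i-t_j|\le1/(9k)$. Consequently
$t_i\ge1/k-4\Delta-1/(9k)\ge1/(2k)$.
\end{proof}

\subsection{The cutting round}

If $D>0$, join $i$ and $j$ whenever $D_{ij}<D/(k-1)$. The numbers $D_{ij}$
obey the triangle inequality, so a pair at distance $D$ is not connected in
this graph. Let $S$ be a smallest connected component. Then $1\le|S|\le k/2$,
and
\begin{equation}\label{eq:split}
 D_{ij}\ge D/(k-1)\qquad(i\in S,\ j\in P\setminus S).
\end{equation}
If $D=0$, let $S$ consist of any one active agent.

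Number the active agents $1,\ldots,k$. Draw a fresh uniform $\theta\in[0,1]$
and set
\[
 \alpha_1=\theta,\qquad \beta_j=\alpha_j+t_j,\qquad
 \alpha_{j+1}=\beta_j+4\Delta\qquad(1\le j\le k).
\]
Thus $\alpha_{k+1}=\alpha_1+1$. The $j$th \emph{window} is the interval of
levels $[\beta_j-\Delta,\alpha_{j+1}+\Delta]$, of length $6\Delta$. The
windows are disjoint modulo one, because $t_j>2\Delta$.

The phase submits all of the following requests in one round.
\begin{enumerate}[leftmargin=*]
\item Each agent $j$ marks the levels $\alpha_j$ and $\beta_j$. Call the
resulting positions $x_j$ and $y_j$.
\item If $|S|\ge2$, divide each window into $\lceil q/k\rceil$ equal parts.
Every agent of $S$ marks all the division levels.
\item If $|S|\ge2$, draw $m$ new samples independently. For each, a uniformly
random agent of $S$ marks a uniformly random level in a uniformly random
window.
\end{enumerate}
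The protocol reports failure if some $x_j$ or $y_j$ violates~\eqref{eq:test}.

\begin{proposition}[One phase]\label{prop:phase}
On a prepared pair $(P,U)$, the phase reports failure with probability at most
$1152k^7/m$. Otherwise it yields a partition of $U$ into shares
$(X_i)_{i\in P}$ and a leftover $T$ such that:
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item $g_{ij}(X)\ge0$ for all $i,j\in P$;
\item $g_{ij}(X)\ge\mu_i(T)$ whenever exactly one of $i,j\in P$ lies in $S$;
\item $\mu_i(T)\le36k^2/q$ for all $i\in P$;
\item if $|S|\ge2$, then $(S,T)$ is prepared.
\end{enumerate}
\end{proposition}
\begin{proof}
Given the old samples, each of $x_j$ and $y_j$ has law $w_j|_R\le2\nu_j$. By
(P2), one of these $2k$ marks lies in $\mathcal B$ with probability at most
$4\sum_j\nu_j(\mathcal B)\le12k\rho(\mathcal B)$. Averaging with
Lemma~\ref{lem:stable} gives the failure bound.

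Assume that the test passes, and let $x_{k+1}$ be $x_1$ shifted by one period.
For every active $i$, the values $H_i(x_j)$ and $H_i(y_j)$ are within $\Delta$
of $\alpha_j$ and $\beta_j$. If $\Delta>0$, this gives
$H_i(x_{j+1})-H_i(y_j)\in[2\Delta,6\Delta]$, and hence
$x_1<y_1<x_2<\cdots<y_k<x_{k+1}$. If $\Delta=0$, then $H_i(y_j)=H_i(x_{j+1})$
for every active $i$, and we replace $y_j$ by $x_{j+1}$.

In both cases the arcs $[x_j,y_j]$ and the gaps $[y_j,x_{j+1}]$ partition $R$.
Let $X_j=W_j\cup[x_j,y_j]$, and let $T$ be the union of the gaps. Then
\begin{equation}\label{eq:leftover}
 2k\Delta\le w_i(T)\le6k\Delta .
\end{equation}
Since $\mu_i\le w_i$ and $6k\Delta\le24k(k+1)/q\le36k^2/q$, this proves (iii).

Agent $j$ values her own arc at exactly $t_j$. By~\eqref{eq:test}, agent $i$
values it within $2(k+1)D_{ij}$ of $t_j$. Together with~\eqref{eq:ideal}, this
gives
\[
 \frac{g_{ij}(X)}{\mu_i(R)}\ge\bigl(\lambda-2(k+1)\bigr)D_{ij}
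 \ge6k(k^2-1)D_{ij},
\]
which proves (i). For a pair separated by $S$, the right side is at least
$6k\Delta\ge w_i(T)$ by~\eqref{eq:split} and~\eqref{eq:leftover}. This proves
(ii).

For (iv), note that $|S|\ge2$ implies $\Delta>0$, so every agent of $S$ values
$T$ positively. Declare all marks other than the new samples to be fixed. Let
$i\in S$ and $\nu_i'=\mu_i(\,\cdot\cap T)/\mu_i(T)$. The $H_i$-image of each
gap lies inside its window. By step~2, an interval of $T$ between consecutive
fixed marks has $w_i$-value at most $6k\Delta/q\le3w_i(T)/q$. This is (P1).

The draws in step~3 are independent of the choices that determine $S$, $T$,
the fixed marks, and the outcome of the test. A new sample made by agent $i$
has a nonatomic law. Its restriction to $T$ is $w_i|_T/(6k\Delta)$, which is
at least $\nu_i'/3$ by~\eqref{eq:leftover}. Averaging over $i\in S$ gives
(P2).
\end{proof}

\subsection{Completion and query accounting}

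\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Take $q=1500n^7$. After the first round, run a phase on $([n],[0,1])$. After
each successful phase, add $X_i$ to the bundle of each active agent $i$. If
$|S|=1$, give $T$ to the agent of $S$ and stop. Otherwise run a phase on
$(S,T)$. Any returned allocation is complete.

Fix two agents $i,j$ and consider the last phase in which both are active.
That phase and all earlier ones contribute nonnegative amounts to $g_{ij}$, by
Proposition~\ref{prop:phase}(i). If neither agent belongs to its set $S$,
neither receives anything later. Otherwise exactly one of them does, and she
later receives a subset of $T$. This lowers $g_{ij}$ by at most $\mu_i(T)$,
which is covered by part (ii). The allocation is therefore envy-free.

Phase number $r$ has between $2$ and $n/2^{r-1}$ active agents. Hence there
are at most $\lgn$ phases and $\lgn+1$ rounds. The total failure probability
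is at most
\[
 \frac{1152n^7}{m}\sum_{r\ge0}2^{-7r}\le\delta .
\]
A round with $k$ active agents creates $O(kq+m)$ marks. In total there are
$O(nq+m\log n)=O(n^8/\delta)$ marks, each costing at most $n+1$ queries.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:partial}]
Take $q=\max\{1500n^7,\lceil36n^2/\eps\rceil\}$ and stop after the first
phase. Parts (i) and (iii) of Proposition~\ref{prop:phase} give the
guarantees. The number of queries is $O(n(nq+m))$.
\end{proof}

\section{A lower bound by round elimination}\label{app:lower}

Fix $n\ge4$ and $N$, and put $h=\lgn\ge2$. We construct a distribution over
profiles, with a small parameter $\eta$ such that $1/\eta$ is an integer.
Constants in $O(\cdot)$ depend only on $n$ and $N$, and $\eta$ is sufficiently
small in terms of them. We write $|A|$ for the length of a set
$A\subseteq[0,1]$.

\begin{proposition}\label{prop:lower}
For every deterministic protocol with at most $h$ rounds and $N$ marks, the
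probability that some complete envy-free allocation has all its endpoints
among the marks is $O(\sqrt\eta)$.
\end{proposition}

All densities below are positive, so every Cut has a unique answer. A Cut
starts at a mark whose values are known. It therefore amounts to asking an
agent $i$ for the point $x$ with $F_i(x)=\ell$, where the \emph{level} $\ell$
is determined by earlier rounds. The level of a named point is the point
itself. We regard $0$ and $1$ as named points of round zero.

\subsection{The hard distribution}

\paragraph{Groups.}
Form a complete binary tree of depth $h$ whose nodes are nonempty
\emph{groups} of agents. The root is $[n]$, and the two children of a group
partition it. This is possible because $n\ge2^h$. Write $n_v$ for the size of
group $v$. The two groups $V_1,V_2$ of depth one have at least two agents
each.

\paragraph{The staircase.}
Put $M=2nN$ and draw $\omega$ uniformly from $[0,1/(2M)]$. The \emph{ramps}
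are the intervals
\[
 J_l=[\omega+l/M,\ \omega+l/M+\eta]\qquad(0\le l<M).
\]
For $1\le l<M$ let $e_l=\xi_l\eta^{l+1}$, where $\xi_l$ is uniform in $[1,2]$.
Let $G$ be the continuous function that is zero before $J_0$ and after
$J_{M-1}$, equals $e_l$ between $J_{l-1}$ and $J_l$, and is linear on each
ramp. Then $0\le G\le2\eta^2$, and $G$ has slopes $O(\eta)$.

\paragraph{The noise.}
Put $s_j=\eta^{M+2j}$ for $j\ge1$. The \emph{grid points of scale $j$} are the
multiples $y$ of $s_j$ in $(0,1)$. Each has a hat function
$\varphi_{j,y}(x)=\max\{0,1-|x-y|/s_j\}$. For a group $v$ of depth
$d\in\{1,\ldots,h-1\}$, let
\[
 Z_v(x)=\sum_{j\in\{2d-1,\,2d\}}\eta s_j\sum_y\zeta_{v,j,y}\,\varphi_{j,y}(x),
\]
where each $\zeta_{v,j,y}$ is uniform in $[0,1]$. All the random variables are
independent. For such a group define
\[
 F_v(x)=x+\ind[v\subseteq V_2]\,G(x)+\sum_{u\supseteq v,\ u\ne[n]}Z_u(x),
\]
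where the sum is over groups, and let $\mu_v$ be the corresponding measure.
Agent $i$ has $F_i=F_v$ for her group $v$ of depth $h-1$.

These functions increase from $0$ to $1$ with piecewise-constant slopes
$1+O(\eta)$. For an agent $i$ in a group $v$ of depth $d\in\{1,\ldots,h-1\}$,
\begin{equation}\label{eq:close}
 |F_i(x)-F_v(x)|\le s_{2d+1},\qquad
 \bigl|F_i(x)-x-\ind[i\in V_2]\,G(x)\bigr|\le s_1 .
\end{equation}

\subsection{Two properties of the transcript}

\begin{lemma}[Hidden ramps]\label{lem:ramps}
With probability $1-O(\eta)$, no mark lies in a ramp.
\end{lemma}
\begin{proof}
Fix every random variable except $\omega$, and list the requests round by
round. Off the ramps, $G$ takes one of $M$ fixed values. A request and the
value of $G$ at its mark determine the position of that mark and all values
revealed there. Hence the request of the first mark to hit a ramp belongs to a
set of at most $M^N$ requests that does not depend on $\omega$.

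Each request in this set produces a mark within $O(\eta^2)$ of the point it
would produce if $G$ were zero. That point does not depend on $\omega$, so it
is within $O(\eta^2)$ of a ramp with probability $O(\eta)$. Take a union
bound.
\end{proof}

Fix a depth $d\in\{1,\ldots,h-1\}$. Call the marks of rounds at most $d$
\emph{old}, and those of round $d+1$ \emph{new}. A new mark is \emph{foreign}
to a group $v$ of depth $d$ unless it was cut by a member of $v$. A grid point
of scale $j$ is \emph{fresh} if its distance from every old mark is at least
$s_j$.

\begin{lemma}[Foreign marks prevent balance]\label{lem:fresh}
With probability $1-O(\sqrt\eta)$, the following holds for every
$d\in\{1,\ldots,h-1\}$, every group $v$ of depth $d$, and both
$j\in\{2d-1,2d\}$. Let $(c_x)$ be integers of absolute value at most $n$,
indexed by the old and new marks. If some fresh grid point $y$ of scale $j$
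satisfies
\begin{equation}\label{eq:weight}
 \Bigl|\sum_{x\text{ foreign to }v}c_x\varphi_{j,y}(x)\Bigr|\ge\frac1{2N},
\end{equation}
then $\bigl|\sum_xc_xF_v(x)\bigr|>\eta^{3/2}s_j$.
\end{lemma}
\begin{proof}
Fix $d,v,j$. Changing the variables $\zeta_{v,j,y}$ at fresh points $y$
changes no $F_i$ at an old mark, and every $F_i$ stays strictly increasing. By
induction on the rounds, such a change preserves the first $d$ rounds, and
hence the set of fresh points. For each set $Y$ of grid points, the event that
$Y$ is the fresh set therefore depends only on the variables other than
$(\zeta_{v,j,y})_{y\in Y}$. Fix $Y$ and fix those other variables within this
event. The variables indexed by $Y$ remain independent and uniform.

The old marks, their $F_v$-values, and the requests of round $d+1$ are now
fixed. So are the positions of the foreign marks, because $Z_v$ does not occur
in the valuation of any agent outside $v$. If a new mark $x$ is cut by a
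member of $v$, then $F_v(x)$ is within $s_{2d+1}\le\eta^2s_j$ of its fixed
level, by~\eqref{eq:close}. For a fixed vector $c$ we obtain
\[
 \sum_xc_xF_v(x)=K+\eta s_j\sum_{y\in Y}\zeta_{v,j,y}
 \sum_{x\text{ foreign}}c_x\varphi_{j,y}(x)+O(\eta^2s_j),
\]
where $K$ is fixed. Under~\eqref{eq:weight}, one uniform variable has a
coefficient of absolute value at least $\eta s_j/(2N)$. The left side is then
within $\eta^{3/2}s_j$ of zero with probability $O(\sqrt\eta)$. Take a union
bound over the at most $(2n+1)^N$ vectors $c$, and over $d,v,j$.
\end{proof}

From now on, assume the conclusions of both lemmas, and let $A$ be a complete
envy-free allocation whose endpoints are marks. Put $A_v=\bigcup_{i\in v}A_i$.

\subsection{Eliminating one round at each depth}

\begin{lemma}[Round elimination]\label{lem:eliminate}
For each $d\in\{1,\ldots,h\}$ there is a partition $(B_v)$ of $[0,1]$, indexed
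by the groups of depth $d$, whose endpoints are marks of rounds at most $d$
and which satisfies $|B_v\triangle A_v|=O(s_{2d-1})$.
\end{lemma}
\begin{proof}
For $d=h$ take $B_v=A_v$. Let $d<h$, and suppose that the partition for depth
$d+1$ has been constructed. Its endpoints are old or new marks.

\emph{Balance inside a group.}
Let $v$ have depth $d$ and children $v',v''$. Two agents $i,i'\in v$ do not
envy each other, and their shares have at most $N$ endpoints each.
By~\eqref{eq:close}, $\mu_v(A_i)-\mu_v(A_{i'})=O(s_{2d+1})$. Define
\[
 C_v=B_{v'}\cup B_{v''},\qquad
 f_v=n_{v''}\ind_{B_{v'}}-n_{v'}\ind_{B_{v''}} .
\]
The sets $C_v$ partition $[0,1]$, and $f_v$ is nonzero exactly on $C_v$.
Extend $f_v$ by zero outside $[0,1]$ and let $c^v_x=f_v(x-)-f_v(x+)$. If
several marks coincide, assign this jump to one of them and zero to the
others. The jumps are integers of absolute value at most $n$. Sum the
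preceding estimate over $i\in v'$ and $i'\in v''$, and use the induction
hypothesis. This gives
\begin{equation}\label{eq:balance}
 \sum_xc^v_xF_v(x)=\int f_v\,d\mu_v=O(s_{2d+1})=O(\eta^2s_{2d}).
\end{equation}

\emph{Clusters.}
Sort the old and new marks, and break the list into \emph{clusters} at every
gap longer than $2s_{2d}$. Each cluster has diameter $O(s_{2d})$. Call a
cluster \emph{remote} if its distance from every old mark is at least
$2s_{2d-1}$. We claim that the points just left and just right of a remote
cluster lie in the same set $C_v$. Suppose instead that its two sides lie in
$C_v$ and $C_u$, with $u\ne v$.

Assume first that the cluster contains a mark $x$ cut by a member of $v$ and a
mark $x'$ cut by a member of $u$. Then $x'$ is foreign to $v$ and $x$ is not.
The grid point $y$ of scale $2d-1$ nearest to $x'$ is fresh, and
$\varphi_{2d-1,y}(x')\ge1/2$. Lemma~\ref{lem:fresh} gives
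$|F_v(x')-F_v(x)|>\eta^{3/2}s_{2d-1}$. This is impossible, since
$|x'-x|=O(s_{2d})=O(\eta^2s_{2d-1})$.

After exchanging $u$ and $v$ if necessary, every mark of the cluster is
therefore foreign to $v$. The function $f_v$ vanishes on exactly one side of
the cluster, so the sum of $c^v_x$ over the cluster is a nonzero integer.
Consider the hats of scale $2d$ that are nonzero at some mark of the cluster.
There are at most $2N$ of them, and their grid points are fresh. They sum to
one at each mark of the cluster and vanish at all other old and new marks. One
of them thus satisfies~\eqref{eq:weight} for $c=c^v$. Now
Lemma~\ref{lem:fresh} contradicts~\eqref{eq:balance}, which proves the claim.

\emph{Rounding to old marks.}
Every cluster that is not remote lies within $3s_{2d-1}$ of an old mark. Take
consecutive old marks $a<b$. Delete from $[a,b]$ the points within $3s_{2d-1}$
of its ends and the convex hulls of the remote clusters. The deleted length is
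$O(s_{2d-1})$. By the claim, all remaining points lie in a single set $C_v$.
Assign $[a,b]$ to $B_v$, choosing $v$ arbitrarily if no point remains. The
resulting partition has old endpoints and satisfies
$|B_v\triangle C_v|=O(s_{2d-1})$. Since $|C_v\triangle A_v|=O(s_{2d+1})$, the
lemma follows.
\end{proof}

\subsection{The two top groups}

\begin{lemma}[A forced length]\label{lem:length}
For some $l\in\{1,\ldots,M-1\}$,
\[
 |A_{V_1}|=\frac{n_{V_1}}n(1+\sigma e_l)+O(\eta^{l+2}).
\]
\end{lemma}
\begin{proof}
Every $F_i$ is within $O(\eta^2)$ of the identity, so envy-freeness gives
$|A_j|=1/n+O(\eta^2)$ for all $j$. No ramp contains a mark, so each ramp $J_l$
has a single owner $o_l$. A share that avoids all ramps consists of at most
$N$ intervals of length at most $1/M$. Its length would be at most $1/(2n)$,
which is too small. Hence the ramps do not all have the same owner.

Let $l$ be the least index with $o_{l-1}\ne o_l$, and put $e=e_l$. Write
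$\approx$ for equality up to $O(\eta e)$. The total increment of $G$ on $A_j$
is
\[
 \sum_{r=1}^{M-1}e_r\bigl(\ind[j=o_{r-1}]-\ind[j=o_r]\bigr)
 \approx e\bigl(\ind[j=o_{l-1}]-\ind[j=o_l]\bigr).
\]
Let $(a,b)=(o_{l-1},o_l)$ for cake and $(a,b)=(o_l,o_{l-1})$ for chores. Set
\[
 z_j=\sigma|A_j|,\qquad z'_j=z_j+e\,\ind[j=a]-e\,\ind[j=b].
\]
Since $s_1=O(\eta e)$, the second bound in~\eqref{eq:close} gives
$\sigma\mu_i(A_j)\approx z_j$ for $i\in V_1$ and
$\sigma\mu_i(A_j)\approx z'_j$ for $i\in V_2$. Put $z=\max_jz_j$ and
$z'=\max_jz'_j$. Envy-freeness implies
\[
 z_j\approx z\quad(j\in V_1),\qquad z'_j\approx z'\quad(j\in V_2).
\]

The group $V_1$ has a member other than $b$, so $z'\ge z-O(\eta e)$. The group
$V_2$ has a member other than $a$, so $z'\le z+O(\eta e)$. Thus $z'\approx z$.
If $a$ were in $V_1$, we would have $z'\ge z+e-O(\eta e)$. If $b$ were in
$V_2$, we would have $z'\le z-e+O(\eta e)$. Therefore $a\in V_2$ and
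$b\in V_1$.

It follows that $z_a\approx z-e$ and that $z_j\approx z$ for every $j\ne a$.
Completeness gives $\sum_jz_j=\sigma$, so $z\approx(\sigma+e)/n$. Finally,
$|A_{V_1}|\approx\sigma n_{V_1}z$, which is the stated formula.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
By Lemma~\ref{lem:eliminate} with $d=1$, the length $|A_{V_1}|$ is within
$O(s_1)$ of a combination of marks from rounds zero and one, with coefficients
in $\{-1,0,1\}$. The levels of these marks do not depend on the profile.
By~\eqref{eq:close} and Lemma~\ref{lem:ramps}, each such mark equals its
level, or its level minus some $e_r$, up to an error of $s_1$. Hence
\[
 |A_{V_1}|=\gamma+\sum_{r=1}^{M-1}m_re_r+O(s_1),
\]
where the $m_r$ are integers in $[-N,N]$, and $\gamma$ belongs to a set of at
most $3^N$ numbers that does not depend on the profile. Comparing with
Lemma~\ref{lem:length} gives
\begin{equation}\label{eq:final}
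 \gamma+\sum_rm_re_r-\frac{n_{V_1}}n(1+\sigma e_l)=O(\eta^{l+2})
\end{equation}
for some $\gamma$, $(m_r)$, and $l$.

Fix one of these $O(1)$ choices. The coefficient of $\xi_l$ on the left
of~\eqref{eq:final} is $(m_l-\sigma n_{V_1}/n)\eta^{l+1}$. Since
$0<n_{V_1}<n$, its absolute value is at least $\eta^{l+1}/n$. So the
unconditional probability of~\eqref{eq:final} is $O(\eta)$. Add these
probabilities to the exceptional probabilities in Lemmas~\ref{lem:ramps}
and~\ref{lem:fresh}.
\end{proof}

\subsection{Randomized protocols and expected rounds}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Choose $\eta$ so that the bound in Proposition~\ref{prop:lower} is less than
$p$ and all densities lie in $[1/2,3/2]$. The distribution does not depend on
the protocol, so the bound holds for each fixed random tape. By Fubini's
theorem, some profile has success probability at most $p$ over the tape.
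\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:exact}]
Restart the protocol of Theorem~\ref{thm:upper} whenever it reports failure.
The expected number of rounds is at most $(h+1)/(1-\delta)$, and the expected
query count is bounded. Let $\delta$ tend to zero.

Conversely, take a protocol as in the statement and fix $p>0$. By Markov's
inequality, there is an $N$ such that, on every profile, the protocol creates
more than $N$ marks with probability at most $p$. Abort it before it exceeds
$N$ marks or $h$ rounds, and apply Theorem~\ref{thm:lower}. On the resulting
profile, the original protocol finishes within $h$ rounds with probability at
most $2p$. Its expected number of rounds there is at least $(1-2p)(h+1)$. Let
$p$ tend to zero.
\end{proof}

\section*{AI methodology}
The results and text of this paper were produced by Claude, an AI system. The
proofs have not been formally verified.

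\end{document}
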